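\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\w}{{\rm W}}
\newcommand{\SW}{{\rm SW}}
\newcommand{\F}{{\rm F}}
\newcommand{\FR}{{\rm FillRad}}
\newcommand{\UW}{{\rm UW}}
\newcommand{\UR}{{\rm UR}}
\newcommand{\rad}{{\rm rad}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\cyl}{{\rm cyl}}
\newcommand{\length}{{\rm length}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Slicings of closed Riemannian manifolds}
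\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 53C20}

\begin{abstract}
We show that every closed Riemannian manifold $M$ of dimension $n\geq 3$ can be mapped to an $(n-1)$-dimensional polyhedron so that the length of every fiber is bounded in terms of $n$ and the volume (or the diameter). If $M$ is orientable, the best bound on the fibers is exactly the homology $1$-waist $\w(M)$ of Nabutovsky, Rotman and Sabourau, in whose definition the fibers may intersect. We also prove that $\w(M)\leq(4n+2)\,\FR(M)$ and that this constant is optimal in every dimension. Finally, for surfaces, where the slicing problem contains Buser's conjecture, we show that Bers' constant in genus $g$ is $O(g^{7/8}\log g)$.
\end{abstract}

\maketitle

\section{Introduction}

There are two natural ways to exhaust a closed connected Riemannian $n$-manifold $M$ by graphs. A \emph{slicing} consists of the fibers of a map from $M$ to a polyhedron of dimension $n-1$. A \emph{sweepout} is the image of a slicing of another space under a degree one map to $M$. The graphs of a slicing are pairwise disjoint, while those of a sweepout may overlap. In both cases, one would like all the graphs to be short.

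\medskip
\noindent{\bf Upper bounds.}
Guth~\cite{guth17} found maps to $(n-1)$-polyhedra whose fibers have \emph{diameter} at most $c_n\vol(M)^{1/n}$; see also~\cite{pap}, \cite{nab}. Slicings with a bound on the \emph{length} were obtained in~\cite{BS} for surfaces, with a constant depending on the genus, and in~\cite{LZ} for $3$-manifolds of positive Ricci curvature. For sweepouts, Nabutovsky, Rotman and Sabourau~\cite{NRS} proved the curvature-free estimate
\begin{equation}\label{eq:NRS}
2\,\FR(M)\leq \w(M)\leq (n+1)\,2^{n+1}\,\FR(M),
\end{equation}
where $\w(M)$ is the min-max length defined below. They remark that the last constant can be lowered to $(n+1)(n+2)$, and they ask whether their estimates hold for slicings; see~\cite[\S1.1]{NRS}.

\medskip
\noindent{\bf Lower bounds.}
Answering a question of Guth~\cite{guth10}, Papasoglu~\cite[\S4]{pap} constructed unit volume metrics on $S^3$ for which every map to $\R^2$ has a fiber of arbitrarily large diameter. He left open whether maps to $2$-complexes with fibers of bounded length always exist.

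\subsection{Slicings and sweepouts}

Throughout, $n\geq2$ and polyhedra are compact. Fundamental classes have coefficients in $\Z$ if $M$ is orientable, and in $\Z_2$ otherwise.

\begin{definition}
A \emph{sweepout} of $M$ is given by a closed $n$-pseudomanifold $N$, a continuous degree one map $\varphi:N\to M$, and a piecewise linear (PL) map $h:N\to T$ to an $(n-1)$-polyhedron whose fibers have dimension at most~$1$. The \emph{homology $1$-waist} of $M$ is
\[
\w(M)=\inf_{\varphi,h}\,\sup_{t\in T}\,\length(\varphi_{|h^{-1}(t)}).
\]
The \emph{slicing waist} $\SW(M)\geq\w(M)$ is the same infimum restricted to $N=M$ and $\varphi={\rm id}$.
\end{definition}

In~\cite{NRS}, the map $h$ is only required to be continuous with polyhedral fibers. We use the PL convention in Theorem~\ref{theo:A}. The other theorems hold with either convention.

\begin{theorem}\label{theo:A}
Let $M$ be a closed orientable $n$-manifold with $n\geq3$. Then $\SW(M)=\w(M)$ for every Riemannian metric on $M$.
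\end{theorem}

Both assumptions are needed: the ratio $\SW/\w$ is unbounded on nonorientable manifolds and on surfaces; see Examples~\ref{ex:nonor} and~\ref{ex:surf}.

\subsection{Sharp homology $1$-waist bounds}

Recall that $\FR(M)$ is the infimum of the numbers $\nu$ such that $M$, embedded in $L^\infty(M)$ by $x\mapsto\dist(x,\cdot)$, bounds in its $\nu$-neighborhood; see~\cite{gro83}. Let $\rad(M)=\min_p\max_x\dist(p,x)\leq\diam(M)$. Our second result gives the optimal upper bound in~\eqref{eq:NRS}.

\begin{theorem}\label{theo:B}
Every closed Riemannian $n$-manifold $M$ satisfies
\begin{align*}
\w(M)&\leq(4n+2)\,\FR(M),\\
\w(M)&\leq(n+1)\,\rad(M).
\end{align*}
For every $n\geq2$, both constants are optimal, already among orientable manifolds.
\end{theorem}

The constant $n+1$ also appears in Rotman's diameter bound for the shortest geodesic net~\cite{rot}. For slicings, we obtain the following estimates.

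\begin{theorem}\label{theo:C}
Let $M$ be a closed Riemannian $n$-manifold with $n\geq3$. Then
\[
\SW(M)\leq 3n^3\,\vol(M)^{1/n}\quad\text{and}\quad \SW(M)\leq 2(n+3)\,\diam(M).
\]
If $M$ is orientable, then $\SW(M)\leq(n+1)\,\diam(M)$ and
\[
\SW(M)\leq(4n+2)\,\FR(M)\leq n(2n+1)\,\vol(M)^{1/n}.
\]
\end{theorem}

This answers Papasoglu's question. Together with Example~\ref{ex:nonor}, it also answers the question of~\cite[\S1.1]{NRS} for $n\geq 3$. Let us mention two consequences.

First, passing to the polyhedron of connected components of the fibers shows that the Urysohn width $\UW_{n-1}(M)$ is at most $\SW(M)$. Combined with Gromov's bound~\cite[Appendix~1]{gro83}, this gives
\[
2\,\FR(M)\leq\UW_{n-1}(M)\leq(4n+2)\,\FR(M)
\]
for orientable manifolds with $n\geq3$. Whether these two invariants are comparable was asked in~\cite[\S1.4]{NRS}.

Second, composing a slicing with a finite-to-one PL map $T\to\R^{n-1}$ gives a map $M\to\R^{n-1}$ such that every connected component of every fiber satisfies the bounds of Theorem~\ref{theo:C}, up to an arbitrarily small error. This is the counterpart for disjoint cycles of the families in~\cite[\S1.2]{NRS}. We do not claim the continuity in the varifold topology obtained there.

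\medskip

The proofs do not start from a degree one map. Away from the vertices of a fine triangulation, $M$ is sliced by tiny graphs, and the obstruction to extending this slicing over a vertex is an $(n-1)$-cycle in the target. We regard these cycles as charges and transport them along the edges until they cancel. When $n\geq3$, the Hurewicz theorem turns every solution of this linear problem into a slicing. The idea of cancelling point singularities along a ``connection'' comes from the dipole construction of Brezis, Coron and Lieb~\cite{BCL}. The use of the dual skeleton of a filling is taken from~\cite{NRS}.

\subsection{Surfaces}

Bers' constant $B_g$ is the least number such that every closed orientable hyperbolic surface of genus $g$ has a pants decomposition with all curves of length at most $B_g$. The volume bound of Theorem~\ref{theo:C} for $n=2$ would imply Buser's conjecture $B_g=O(\sqrt g)$; see~\cite{bus}, \cite{guth10}. We do not prove this conjecture. Parlier~\cite{par} recently bounded the \emph{total} length by $O((g\log g)^{3/2})$, but the known upper bounds on $B_g$ are linear in $g$. We obtain a sublinear one.

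\begin{theorem}\label{theo:D}
There is a constant $C$ such that $B_g\leq C\,g^{7/8}\log g$ for every $g\geq2$.
\end{theorem}

\section{Connections}\label{sec:conn}

In this section, we set up the linear problem behind Theorems~\ref{theo:A}--\ref{theo:C}.

\medskip

Let $d=n-1$. Chains are PL and are identified with their subdivisions. The support of a chain $z$ is denoted by $|z|$. Mapping cylinders of simplicial maps are triangulated so that the cylinders over subcomplexes are subcomplexes; see~\cite{coh}. For a simplex $\sigma$ of a simplicial complex, $\hat\sigma$ is its barycenter. The \emph{dual cell} $D_\sigma$ is the set of points whose barycentric coordinates attain their maximum at every vertex of $\sigma$.

Triangulations $K$ of $M$ are subdivisions of a fixed smooth triangulation. Denote by $\Gamma$ the $1$-skeleton of $K$. The \emph{mesh} $\mu$ of $K$ is the largest norm of a vector $x-y$, with $x,y$ in a simplex, seen as a tangent vector at any point of this simplex. We say that $K$ is \emph{$\eps$-fine} if $\mu\leq\eps$ and $\dist_\Gamma\leq\dist_M+\eps$ on the vertices.

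\begin{lemma}
For every $\eps>0$, there is an $\eps$-fine triangulation.
\end{lemma}

\begin{proof}
Realize a triangulation $K_0$ of small mesh $\mu_0$ linearly in a Euclidean space, and join every two of its vertices by an almost minimizing PL path. Choose finitely many hyperplanes so that each simplex of $K_0$ and each segment of these paths is an intersection of closed half-spaces bounded by them. They cut $K_0$ into convex cells. Let $K$ be the barycentric subdivision of this decomposition. If a vertex of the decomposition is interior to a simplex $\sigma$ of $K_0$ of positive dimension, some line of the arrangement leads from it to $\partial\sigma$ along edges. Thus, every vertex of $K$ is within distance $(n+1)\mu_0$ in $\Gamma$ of a vertex of $K_0$, and the lemma follows.
\end{proof}

For a vertex $v$ of $K$, the sphere $S_v=\partial D_v$ is the union of the $d$-balls $D_e$ dual to the edges $e$ at $v$. Let $C=\bigcup_vS_v$. A point of $C$ lies in at most $n+1$ spheres $S_v$.

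Let $R$ be either $\Z_2$ or the orientation system $\OO$ of $M$, which is $\Z$ if $M$ is oriented. For a polyhedron $T$, consider $C_*(\Gamma;R)\otimes C_*(T)$, with the commuting boundary operators $\partial_1,\partial_2$ of the two factors. The second factor has coefficients in $\Z_2$ or $\Z$ accordingly. Let
\[
q=\sum_v v\otimes[S_v]\qquad\text{and}\qquad\xi_0=\sum_e e\otimes[D_e],
\]
where $S_v$ is oriented by the local orientation at $v$, and $D_e$ so that $\partial_1\xi_0=q$.

\begin{definition}
An \emph{$R$-connection} on $K$ is a chain $\xi=\sum_e e\otimes z_e$ in $C_1(\Gamma;R)\otimes C_d(T)$, where $T\supseteq C$ is a $d$-polyhedron, such that
\[
\partial_1\xi=q\qquad\text{and}\qquad\partial_2\xi=0.
\]
Its \emph{carrier} at $t\in T$ is the union of the edges $e$ with $t\in|z_e|$. Its \emph{cost} is the maximal length of a carrier. Denote by $\F_R(M)$ the infimum of the numbers $L$ such that triangulations of arbitrarily small mesh carry $R$-connections of cost at most $L$. We write $\F(M)$ for $\F_\Z(M)$ if $M$ is orientable, and for $\F_{\Z_2}(M)$ otherwise.
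\end{definition}

Fillings of $M$ give rise to connections as follows.

\begin{lemma}\label{lem:label}
Let $R=\Z$ or $\Z_2$. Let $X$ be a finite simplicial complex containing $M$ and the cells $D_v$ as subcomplexes, and let $\beta$ be a simplicial chain with $\partial\beta=[M]$. Label each $(n+1)$-simplex of $X$ by a vertex of $K$, and each $n$-simplex of $D_v$ by $v$. For each $n$-simplex $\rho$ of $X$, let $H_\rho\subseteq\Gamma$ be a connected subgraph containing the labels of all labeled simplices containing $\rho$. Then there is a connection whose carrier at $x$ lies in $\bigcup_{\rho\ni x}H_\rho$.
\end{lemma}

\begin{proof}
Write $\beta=\sum\beta_\sigma\sigma$. Let $A=\sum v\otimes[D_v]$ and $B=\sum{\rm label}(\sigma)\otimes\beta_\sigma\sigma$. Since $\partial\beta=[M]$, the coefficient of $\rho$ in $A-\partial_2B$ is a $0$-chain of $H_\rho$ of total weight zero. It bounds a chain $c_\rho$ of $H_\rho$. The chain $\xi=\sum c_\rho\otimes\partial\rho$ satisfies $\partial_2\xi=0$ and $\partial_1\xi=\partial_2A=q$. Take for $T$ the $d$-skeleton of $X$.
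\end{proof}

The cost ignores multiplicities, so we need to control them separately. A simplicial $d$-cycle has \emph{thickness at most $m$} if, around every $(d-1)$-simplex, the absolute values of its coefficients add up to at most $2m$. From now on, $m=1$ if $R$ is $\Z$ or $\Z_2$, and $m=2$ if $R=\OO$ is nontrivial.

\begin{lemma}\label{lem:thin}
If $K$ carries an $R$-connection of cost $L$, then it carries one of cost at most $L+n^2\mu$ whose cycles $z_e$ have thickness at most $m$.
\end{lemma}

\begin{proof}
Triangulate $T$ so that $\xi$ and $\xi_0$ are simplicial. For a simplex $\tau$, let $H_\tau$ be the union of the carriers of $\xi$ and $\xi_0$ at $\hat\tau$. Its length is at most $L+n^2\mu$, and $H_\sigma\subseteq H_\tau$ if $\tau\subseteq\sigma$. We have $\xi=\xi_0+\sum_\sigma\eta_\sigma\otimes\sigma$, where $\eta_\sigma$ is a $1$-cycle of $H_\sigma$. The coefficient of a $(d-1)$-simplex in $\partial_2\xi_0$ is zero or the boundary of a triangle of $K$.

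Suppose that $m=1$. Decompose $\eta_\sigma$ into simple cycles of $H_\sigma$. For each summand $c$, attach to $T$ a new copy $\sigma'$ of $\sigma$ along its $(d-2)$-skeleton, and replace $c\otimes\sigma$ by $c\otimes\sigma'$. This does not change $\partial_1\xi$. For each $(d-1)$-simplex $\tau$, the part of $\partial_2\xi$ on $\tau$ and its copies is now $\sum c_i\otimes\tau_i$. Here the copies $\tau_i$ are distinct, the $c_i$ are simple cycles of $H_\tau$, and $\sum c_i=0$.

We can \emph{move} a cycle $c$ from one copy of $\tau$ to another by attaching a new $d$-ball $B$ bounded by the two copies and adding $c\otimes[B]$ to $\xi$. Fix a spanning forest $\mathcal F$ of $H_\tau$. If $c_i$ has at least two edges outside $\mathcal F$, a shortest path of $\mathcal F$ between two components of $c_i\cap\mathcal F$ is a chord of $c_i$. It splits $c_i$ into two simple cycles, each with fewer edges outside $\mathcal F$. Move them to two new copies of $\tau$, and repeat. We end up with fundamental cycles of $\mathcal F$, up to sign. Since their sum vanishes, they can be cancelled in pairs by further moves.

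Now $\partial_2\xi=0$. Around each copy of $\tau$, each edge of $\Gamma$ occurs on at most two $d$-cells, with coefficients $\pm1$. Every new carrier lies in one of the graphs $H_\tau$, with $\tau$ a simplex of the original $T$.

Suppose that $m=2$, and let $\tilde H\to H$ denote the orientation cover over a subgraph $H$. The map $C_*(\tilde H;\Z)\to C_*(H;\OO)$ is onto, and its kernel consists of the full preimages of integral chains. Since the transfer $H_0(H)\to H_0(\tilde H)$ is injective, every twisted $1$-cycle lifts to a cycle. We can therefore run the same construction with simple cycles of $\tilde H_\tau$. The sum $\sum c_i$ is now the full preimage of a sum of simple cycles $a_j$. The preimage of $-a_j$ consists of one or two simple cycles and vanishes as a twisted chain. So we may move these cycles out of a new copy of $\tau$ and add them to the list, whose sum becomes zero. Since each edge has two lifts, the final thickness is at most~$2$.
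\end{proof}

\section{Connections and slicings}

We show that connections can be realized by sweepouts and, when $n\geq3$, by slicings.

\medskip

An \emph{enlargement} of a $d$-polyhedron $T$ is a $d$-polyhedron containing $T$. The following lemma is the only place where $n\geq3$ is used. Its proof is a variant of the usual ``bad simplex'' argument.

\begin{lemma}\label{lem:ext}
Let $d\geq2$. Every null-homologous PL map $g:\partial B^n\to T$ with fibers of dimension at most $1$ extends to a PL map from the ball $B^n$ to an enlargement of $T$, with fibers of dimension at most $1$.
\end{lemma}

\begin{proof}
Make $g$ simplicial, and enlarge $T$ to the $d$-skeleton of a simplex. This skeleton is $(d-1)$-connected. By the Hurewicz theorem and relative simplicial approximation, $g$ extends simplicially to $B^n$. Call a simplex $\sigma$ \emph{bad} if $\dim\sigma-\dim g(\sigma)\geq2$. A simplex with a bad face is bad, and no bad simplex lies in $\partial B^n$.

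Perform a stellar subdivision at a minimal bad simplex $\sigma$, and send the new vertex $b$ to a new vertex of the target. A new simplex $b*\rho$ has an image of dimension at most $\dim g(\rho\cup\sigma)+1\leq d$, since $\rho\cup\sigma$ spans a bad simplex. Moreover, $b*\rho$ is bad only if $\rho$ is. Hence the number of minimal bad simplices decreases, and we conclude by induction.
\end{proof}

We will need \emph{connected sums} of finite-to-one PL maps $s_1,s_2$ from oriented $d$-manifolds to $T$, where $d\geq1$. Choose small $d$-simplices $\delta_i$ embedded by $s_i$, with disjoint images. Attach an oriented $d$-ball $B$ to $T$ by identifying two simplices in its interior with the $s_i(\delta_i)$, preserving orientations. The double of $B$ folds onto $B$. Remove the $\delta_i$ from the two manifolds and from the negative sheet of the double, and glue along the boundaries. The resulting map represents the sum of the chains of $s_1$ and $s_2$. The number of preimages of a point of $T$ is unchanged, except on $s_i(\partial\delta_i)$, where it increases by one. New points have at most two preimages.

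Number the vertices of a $d$-complex as $w_1,w_2,\dots$, and let $t_1,t_2,\dots$ be the barycentric coordinates of a point $t$. For an integer $i\geq1$, we say that $t$ is \emph{$i$-regular} if the nonzero numbers among the $t_j/i^j$ are pairwise distinct. Observe that
\begin{equation}\label{eq:reg}
\text{every point is $i$-regular for all but at most $\tbinom n2$ values of $i$.}
\end{equation}

\begin{lemma}\label{lem:sphere}
Let $z\neq0$ be an integral $d$-cycle of $T$ of thickness at most $m$. For every $i\geq1$, it is represented by a PL map $s_i$ from $S^d$ to an enlargement of $T$, with $s_i(S^d)\cap T=|z|$, under which every $i$-regular point of $T$ has at most $m$ preimages. The cardinality of all fibers of $s_i$ is bounded independently of $i$.
\end{lemma}

\begin{proof}
We may assume that $T=|z|$. For $i=1$, we argue by induction on the dimension. The induction starts from the fact that a reduced $0$-cycle of thickness at most $m$ is a sum of at most $m$ zero-spheres.

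For a vertex $w$, the part of $z$ in $D_w$ is a cone $w*\ell_w$, where $\ell_w$ is a subdivided copy of the link of $w$ in $z$. This link has thickness at most $m$, and $\sum_w\ell_w=\partial z=0$. Represent $\ell_w$ by induction in a $(d-1)$-polyhedron $L_w\supseteq|\ell_w|$. Attach to $T$ the cones $w*L_w$ along $w*|\ell_w|$, and then the cone $a*\bigcup_wL_w$ with a new apex $a$. The suspensions of the spheres representing the $\ell_w$ together represent $\sum_w(w*\ell_w-a*\ell_w)=z$. A $1$-regular point of $T$ is either a vertex $w$, or lies on the open segment from $w$ to a $1$-regular point of its link. In both cases, it has at most $m$ preimages. Let $s_1$ be the connected sum of these suspensions, formed outside $T$.

For general $i$, move each barycenter $\hat\sigma$ to the point of $\sigma$ with coordinates proportional to $i^j$, and extend affinely over the barycentric subdivision. This homeomorphism of $T$ preserves $z$ and takes the $1$-regular points onto the $i$-regular points. Transporting $s_1$ and its enlargement by it gives $s_i$.
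\end{proof}

\begin{proposition}\label{prop:real}
We have $\w(M)\leq\F(M)$. If $n\geq3$, then $\SW(M)\leq m\,\F_\OO(M)$, where $m=1$ if $M$ is orientable and $m=2$ otherwise.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:thin}, it suffices to start from a connection of cost $L$ and thickness at most $m$, and to produce fibers of length at most $mL+(n+4)\mu$.

Let $M_0$ be obtained from $C$ by attaching the cylinders $S_v\times[0,1]$ along $S_v\times\{0\}$. Let $\hat M$ be obtained from $M_0$ by capping each $S_v\times\{1\}$ with a cone $B_v$. Give $C$ its barycentric triangulation, and the cylinders the staircase triangulation defined by an order of the vertices. For $0\leq s<1$, define $\varphi_s:\hat M\to M$ as follows. It is affine on simplices and is the identity on $C$. It sends the apex of $B_v$ to $v$, and a vertex $(u,1)$ of $\partial B_v$ to $v+s(u-v)$.

For $s>0$, this map is a PL homeomorphism. The map $\varphi_0$ collapses $B_v$ to $v$. It takes the vertical segment over $x=\sum x_uu$ to a broken line with sides $x_u(v-u)$, of length at most $\mu$. We measure lengths in $\hat M$ through $\varphi_0$. The fibers of the projection $M_0\to C$ then have length at most $(n+1)\mu$. Since $\partial_1\xi=\partial_1\xi_0$, we have
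\begin{equation}\label{eq:balance}
[S_v]=\sum_{e\ni v}\pm[D_e]=\sum_{e\ni v}\pm z_e
\end{equation}
for every $v$, with the same signs in both sums.

\medskip
\noindent\emph{Sweepouts.} Here $R=\Z$ or $\Z_2$. Take the disjoint union of $M_0$ and the products $|z_e|\times e$. Map it to $M$ by $\varphi_0$ and by the projections to $e$. Map it to $T$ by the projections to $C$ and $|z_e|$. By~\eqref{eq:balance}, the boundary $d$-simplices over each $v$ can be glued in pairs having the same image in $T$ and cancelling each other. Since the thickness is at most~$1$, every $d$-simplex of a triangulation of the result lies in exactly two $n$-simplices. Let $N$ be the strongly connected component containing $M_0$. A generic point of $M$ has a single preimage in $N$, so $N\to M$ has degree one. The fibers have length at most $L+(n+1)\mu$.

\medskip
\noindent\emph{Slicings.} Here $R=\OO$. Fix a large integer $k$. For each edge $e$ with $z_e\neq0$, choose a small $d$-simplex $\delta_e$ in the interior of a $d$-simplex of $D_e$. For $1\leq i\leq k$, let $g_{e,i}$ be the connected sum of the inclusion $D_e\to T$ with the map $s_i$ of Lemma~\ref{lem:sphere} for $-z_e$. We form this sum inside $\delta_e$ and at a simplex of the sphere mapped outside $T$. We use disjoint enlargements for distinct pairs $(e,i)$. Then $g_{e,i}$ represents $[D_e]-z_e$, and a point outside $T$ lies in the image of at most one $g_{e,i}$. By~\eqref{eq:reg}, every point $t$ satisfies
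\begin{equation}\label{eq:avg}
\sum_e\frac{\length(e)}k\sum_{i=1}^k\#\big(\delta_e\cap g_{e,i}^{-1}(t)\big)\leq mL+2\mu+O(1/k),
\end{equation}
with an implied constant independent of $k$ and $t$. By Lemma~\ref{lem:ext}, after a further enlargement, $g_{e,i}$ and $g_{e,i+1}$ are joined by a PL homotopy supported in $\delta_e$ whose fibers have dimension at most $1$.

The two cylinders over $D_e$ form a tube $D_e\times[-1,1]\subseteq M_0$, whose axis $\{\hat e\}\times[-1,1]$ is mapped by $\varphi_0$ onto $e$. Divide $[-1,1]$ into $k$ intervals corresponding to equal parts of $e$. Let $\theta$ be a PL homeomorphism of $D_e$, fixed on the boundary, which restricts on $\delta_e$ to a homothety of small ratio centered at $\hat e$. Over the $i$-th interval, replace the projection of the tube to $D_e$ by $g_{e,i}\circ\theta^{-1}$. Over short intervals around the division points, insert the homotopies, also precomposed with $\theta^{-1}$. This defines a PL map $h$ on $M_0$.

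As the ratio of $\theta$ and the short intervals shrink, the part of a fiber of $h$ in the sets $\theta(\delta_e)\times[-1,1]$ has length at most the left-hand side of~\eqref{eq:avg} plus $o(1)$, uniformly in $t$. Indeed, the homotopies are fixed, so they contribute boundedly many segments whose lengths tend to zero. The rest of the fiber has length at most $(n+1)\mu$.

By~\eqref{eq:balance}, the restriction of $h$ to $\partial B_v$ is null-homologous. Extend $h$ over the balls $B_v$ by Lemma~\ref{lem:ext}. This adds no length, since $\varphi_0$ is constant on $B_v$. Finally, each fiber meets each simplex of a suitable fixed triangulation of $\hat M$ in at most one segment. Hence its length measured through $\varphi_s$ converges uniformly as $s\to0$, and $h\circ\varphi_s^{-1}$ is the desired slicing for small $s>0$.
\end{proof}

\section{Connections and homology $1$-waist}

We extract a connection from a sweepout and derive Theorem~\ref{theo:A}.

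\begin{proposition}\label{prop:FW}
We have $\F(M)\leq\w(M)$.
\end{proposition}

\begin{proof}
Consider a sweepout with fibers of length at most $L$, and make $h:N\to T$ simplicial. Every $n$-simplex $\sigma$ of $N$ contains exactly one edge collapsed by $h$. Orient the collapsed edges. For $t\in h(\sigma)$, let $\sigma_t:[0,1]\to\sigma$ be the corresponding affine parametrization of the possibly degenerate segment $\sigma\cap h^{-1}(t)$.

Choose a large integer $k$, and then a very fine subdivision $T_1$ of $T$. For a vertex $w$ of $T_1$, let $D^i_w$ be the set where the numbers $t_j/i^j$ attain their maximum at $w$. If $t\in D^i_w$, then $w$ is a vertex of the smallest simplex containing $t$, and $w$ is unique when $t$ is $i$-regular. Cut $N$ into the \emph{bricks}
\[
U(\sigma,i,w)=\big\{\sigma_t(s)\mid t\in h(\sigma)\cap D^i_w,\ \tfrac{i-1}k\leq s\leq\tfrac ik\big\},\qquad1\leq i\leq k.
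\]
Label this brick by the point $\varphi(\sigma_w(a_i))$, where $a_i=\frac{i-1}{k-1}$.

Let $X_1$ be the mapping cylinder of a simplicial approximation of $\varphi$. It carries a chain with boundary $[M]-[N]$, and a map $\Phi:X_1\to M$ extending $\varphi$ and the identity of $M$. Triangulate $X_1$ finely and label the dual cell of each vertex $y$ by $\Phi(y)$. Let $X_2$ be the mapping cylinder of $h$. Since $\dim T<n$, the cylinder over $[N]$ has boundary $[N]$. Give the cylinder over a brick the label of this brick. Thus, $[M]$ bounds in $X=X_1\cup_NX_2$.

Last, choose an $\eps$-fine triangulation $K$ with $\eps$ very small, and move the labels to nearest vertices. Fix a shortest edge path between every two vertices, and let $H_\rho$ be the union of the paths between the labels around $\rho$. We estimate the carriers given by Lemma~\ref{lem:label}.

Let $y\in\sigma$ and $t=h(y)$. If $\sigma_t$ is nonconstant, then $y$ lies in at most $2n$ bricks of $\sigma$. If $\sigma_t$ is constant, then so is $\sigma_w$ whenever $t\in D^i_w$, and the bricks of $\sigma$ containing $y$ have at most $n$ distinct labels. Hence the number of labels around a point of $X\setminus T$ is bounded in terms of the initial triangulation of $N$. These labels are arbitrarily close to each other, so the carrier at such a point is arbitrarily short.

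The carrier at $t\in T$ lies in the union of the paths between the labels of two bricks having a common point $y\in h^{-1}(t)$. The number of such pairs is bounded in terms of $N$ and $k$. The label of a brick $U(\sigma,i,w)$ containing $y$ tends to $\varphi(\sigma_t(a_i))$ as $T_1$ gets finer, uniformly in $t$. There are two cases.

\emph{Case 1.} The smallest simplex containing $y$ has no collapsed edge. Then $y$ is an endpoint of $\sigma_t$, and $\sigma_t(a_i)=y$ for every brick containing $y$. The corresponding paths have negligible total length.

\emph{Case 2.} The point $y$ is interior to an edge of the fiber. Then $\sigma_t$ and the relevant maps $\sigma_w$ do not depend on the $n$-simplex $\sigma\ni y$. The paths between bricks with the same index $i$ are again negligible. For this edge of the fiber, there is a single path from index $i$ to index $i+1$ when $t$ is both $i$-regular and $(i+1)$-regular. Its length is almost $\dist(\varphi\sigma_t(a_i),\varphi\sigma_t(a_{i+1}))$. By~\eqref{eq:reg}, there are at most $n^2$ other indices. Each gives at most $n^2$ paths, whose lengths tend to zero uniformly as $k\to\infty$.

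Summing over the edges of the fiber, we see that the cost is at most $L+o(1)$.
\end{proof}

Theorem~\ref{theo:A} follows from Propositions~\ref{prop:real} and~\ref{prop:FW}.

\section{Filling radius, diameter and volume}

We construct connections of small cost and derive the inequalities of Theorems~\ref{theo:B} and~\ref{theo:C}.

\medskip

The singular fibers in~\cite{NRS} are whole $1$-skeleta of cells of a filling. We replace them by unions of maximal spanning trees for generically varying weights.

\begin{proposition}\label{prop:FR}
We have $\F(M)\leq(4n+2)\,\FR(M)$.
\end{proposition}

\begin{proof}
Let $\nu>\FR(M)$ and let $K$ be $\eps$-fine. Subdivide finely a singular chain bounding the fundamental cycle of $K$ in the $\nu$-neighborhood of $M$. Send each of its vertices to a vertex of $K$ within distance $\nu+\eps$. For a point of $M$, choose a vertex of the smallest simplex containing it. This shows that $[M]$ bounds in the complex $P\supseteq K$ whose simplices are the sets of at most $n+2$ vertices of $K$ of diameter at most $2\nu+3\eps$. Represent each edge of $P$ by a path of $\Gamma$ of length at most $2\nu+4\eps$.

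For each edge $e$ of $P$, define a weight function $\omega_e$ on $P$, affine on the simplices of the barycentric subdivision $P'$. We take $\omega_e(\hat\sigma)$ positive and generic if $e\subseteq\sigma$, and zero otherwise. Let $x$ lie in an open simplex $\hat\sigma_0\cdots\hat\sigma_j$ of $P'$, with $\sigma_0\subset\dots\subset\sigma_j=\sigma$. Then $\omega_e(x)>0$ exactly for the edges of $\sigma$. These weights satisfy at most $j$ independent equations $\omega_e(x)=\omega_{e'}(x)$. Indeed, $j+1$ such equations would place $\omega(\hat\sigma)$ in the sum of a subspace of codimension $j+1$ and the span of $\omega(\hat\sigma_0),\dots,\omega(\hat\sigma_{j-1})$. This is excluded by a generic choice, made by induction on $\dim\sigma$.

Let $G_x$ be the union of the spanning trees of $\sigma$ of maximal weight for $\omega(x)$. All these trees have the same multiset of weights, so at most $j$ edges of $G_x$ lie outside a fixed one. Thus,
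\begin{equation}\label{eq:edges}
G_x\text{ has at most }\dim\sigma+j\text{ edges.}
\end{equation}

Label the dual cell in $P$ of each vertex $v$ by $v$, and subdivide $P'$ along the sets $\{\omega_e=\omega_{e'}\}$. An $n$-simplex $\rho$ of the subdivision has only one label around it, unless it lies in a simplex $\hat\tau_1\cdots\hat\tau_{n+1}$ of $P'$ with $\dim\tau_i=i$. In this case, its labels are the endpoints $v,v'$ of $\tau_1$. The simplex $\tau_{n+1}$ has the same unique maximal spanning tree at all interior points of $\rho$. Let $H_\rho$ be the image in $\Gamma$ of the path from $v$ to $v'$ in this tree.

Let $x\in\rho$, with $j$ and $\sigma$ as above. Then $j\leq n$ and $\tau_1\subseteq\sigma\subseteq\tau_{n+1}$. At interior points of $\rho$ close to $x$, the edges of $\sigma$ are heavier than all other edges. So the greedy algorithm first builds a spanning tree of $\sigma$. This tree contains the path from $v$ to $v'$, and it is maximal for $\omega(x)$ by continuity. Hence $H_\rho$ lies in the image of $G_x$. By~\eqref{eq:edges} and Lemma~\ref{lem:label}, there is a connection of cost at most $(2n+1)(2\nu+4\eps)$.
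\end{proof}

The Alexandrov width $\UR(M)$ is the infimum of the numbers $r$ such that $M$ has a map to a $d$-polyhedron with every fiber in a ball of radius $r$. By Nabutovsky's theorem~\cite[Theorem~1.2]{nab},
\begin{equation}\label{eq:nab}
\max\{\FR(M),\UR(M)\}\leq\tfrac n2\,\vol(M)^{1/n}.
\end{equation}

\begin{proposition}\label{prop:rad}
We have $\F(M)\leq(n+1)\,\rad(M)$. Moreover,
\[
\F_\OO(M)\leq(n+3)\,\rad(M)\quad\text{and}\quad\F_\OO(M)\leq(2n^2+n+1)\,\UR(M).
\]
\end{proposition}

\begin{proof}
Let $K$ be $\eps$-fine. We omit errors of order $\eps$. Join a vertex $p$ near a center of $M$ to each vertex $v$ by an edge path $\gamma_v$ of length at most $\rad(M)$. The chain $\xi=\sum\gamma_v\otimes[S_v]$ has cost at most $(n+1)\,\rad(M)$, and $\partial_1\xi=q-p\otimes\sum[S_v]$. For $R=\Z$ or $\Z_2$, the last sum vanishes.

If $\OO$ is nontrivial, transport a local orientation from $p$ along the $\gamma_v$. Then $\sum[S_v]=2z$ for an integral cycle $z$. Some loop $\gamma=\gamma_ve\gamma_{v'}^{-1}$ reverses the orientation, so that $\partial\gamma=\pm2p$. Adding $\pm\gamma\otimes z$ to $\xi$ proves the second inequality.

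Let $r>\UR(M)$. By simplicial approximation, there is a simplicial map $f$ from $K$ to a $d$-complex $Y$ with the following property. For each vertex $w$ of $Y$, some vertex $p_w$ of $K$ is joined to every vertex $v\in f^{-1}(w)$ by an edge path $\gamma_v$ of length at most $r$. In the mapping cylinder of $f_{|C}$, let $z_e=\partial\,\cyl[D_e]$. Since $f_*[S_v]=\partial f_*[D_v]=0$, we have $\partial\,\cyl[S_v]=[S_v]$. So $\sum e\otimes z_e$ is an $\OO$-connection.

For $e=vv'$, let $e^*$ be a shortest edge path with the same endpoints and the same transport of orientations as $\gamma_ve\gamma_{v'}^{-1}$. Choose it to depend only on these data, up to reversal. Its length is at most $2r$, and
\[
\sum_v\gamma_v\otimes[S_v]+\sum_ee^*\otimes z_e
\]
is again a connection. A point of $|z_e|$ projects into the open stars of $f(v)$ and $f(v')$, and a point of $Y$ lies in at most $n$ open stars. Thus, a carrier involves at most $2\binom n2+n=n^2$ nonconstant paths $e^*$, and at most $n+1$ paths $\gamma_v$.
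\end{proof}

The inequalities of Theorems~\ref{theo:B} and~\ref{theo:C} follow from Propositions~\ref{prop:real}, \ref{prop:FR} and~\ref{prop:rad}, together with~\eqref{eq:nab}.

\section{Optimality}

We show that the constants of Theorem~\ref{theo:B} cannot be lowered. In this section, $h$ is only assumed continuous with polyhedral fibers, and homology has coefficients in $\Z_2$ unless stated otherwise.

\medskip

We identify a poset with its order complex; see~\cite{bjo} for the standard facts used below. For a graph $H$, let $\mathcal C(H)$ be the poset of its nonempty connected subgraphs.

\begin{lemma}\label{lem:poset}
If $H$ is a finite connected graph with first Betti number $b$, then $H_j(\mathcal C(H),\mathcal C(H)\setminus\{H\})=0$ for $j>b+1$.
\end{lemma}

\begin{proof}
The posets $\mathcal C(H\setminus e)$ cover $\mathcal C(H)\setminus\{H\}$. Their intersections are the posets $\mathcal C(H\setminus B)$, with $B$ a set of edges, and these have contractible components. By the Mayer--Vietoris spectral sequence, the relative homology is that of the complex
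\[
\mathcal K_j(H)=\bigoplus_{\#B=j}H_0(H\setminus B).
\]
We argue by induction on the number of edges, allowing loops and multiple edges. The complex $\mathcal K(H)$ is the mapping cone of $\mathcal K(H\setminus e)\to\mathcal K(H/e)$. If $e$ is a loop, this map is an isomorphism. If $e$ is neither a loop nor a bridge, the two graphs are connected with Betti numbers $b-1$ and $b$, and the induction applies.

There remains the case of a tree, which is clear if there is at most one edge. Otherwise, consider the exact sequences $0\to C_1(H\setminus B)\to C_0(H)\to H_0(H\setminus B)\to0$. The complexes formed by the first two terms are sums of augmented chain complexes of nonempty simplices. Hence $\mathcal K(H)$ is acyclic.
\end{proof}

Both examples start from a length space $X$ made of a round sphere $\Sigma\subseteq\R^{n+1}$ of very large radius, centered at the origin, with a graph attached. Replace the edges of the graph by thin tubes and its free vertices by tiny spheres. This gives a closed orientable Riemannian $n$-manifold $M$ and a surjective $(1+\eps)$-Lipschitz map $\pi:M\to X$ which changes distances by at most $\eps$, with $\pi_*[M]=[\Sigma]$.

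\begin{proposition}\label{prop:sharp1}
The supremum of $\w/\FR$ over closed orientable Riemannian $n$-manifolds is $4n+2$.
\end{proposition}

\begin{proof}
Let $P$ be a triangulation of mesh at most $\eps$ of the ball bounded by $\Sigma$. Let $X$ be the union of $\Sigma$ and the edges of $P$, where every edge outside $\Sigma$ is given length $1$. Send the barycenter of each simplex of $P$, with vertex set $A$, to the function $\dist_X(A,\cdot)+\frac12\diam_X(A)$. This function is within $\frac12\diam_X(A)$ of every point of $A$ in $L^\infty(X)$. Extending affinely, we see that $\Sigma$ bounds in the closed $\frac12$-neighborhood of $X$. Composing with $\pi^*:L^\infty(X)\to L^\infty(M)$ gives $\FR(M)\leq\frac12+\eps$.

Fix an integer $k\geq2$. Suppose that $M$ has a sweepout such that $\Psi=\pi\circ\varphi$ has length less than $(2n+1)(1-\frac1k)$ on every fiber. It suffices to derive a contradiction.

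Let $\Delta\subseteq\R^{n+1}$ be a regular simplex centered at the origin, with vertices $a_0,\dots,a_{n+1}$. Sending each vertex $x$ of $P$ to a vertex $a_i$ maximizing $\langle x,a_i\rangle$ defines a simplicial map $u$ from $X$ to $\Delta$. Since $\Sigma$ is large, the $(2n+3)$-neighborhood of each point of $\Sigma$ is mapped into a facet. Thus $u(X)\subseteq\partial\Delta$. As $\langle x,u(x)\rangle>0$ on $\Sigma$, we have $u_*[\Sigma]\neq0$ in $H_n(\partial\Delta)$.

Divide each unit edge of $X$ into $k$ equal parts, and let $G$ be the resulting $1$-skeleton. For $Y\subseteq X$, let $c(Y)\subseteq G$ consist of the vertices and edges whose dual cells meet $Y$. It is connected if $Y$ is. If $Y$ is compact, its small neighborhoods give the same subgraph. Let $\QQ_0\subseteq\mathcal C(G)$ consist of the subgraphs $H$ such that $u(H)$ misses a vertex of $\Delta$. Let $\QQ$ be obtained by adding all connected subgraphs with first Betti number at most $n-1$. Adding them in increasing order and using Lemma~\ref{lem:poset}, we see that
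\begin{equation}\label{eq:inj}
H_n(\QQ_0)\to H_n(\QQ)\text{ is injective.}
\end{equation}

We claim that $c(Y)\in\QQ$ whenever $Y$ is the image under $\Psi$ of a component of a fiber. Otherwise, $c(Y)$ is disjoint from $\Sigma$, contains at least $n+2$ vertices of $P$, and has Betti number at least $n$. It therefore contains at least $2n+1$ whole unit edges. Being connected, $Y$ covers each of them except for a gap of length at most $\frac1k$. This contradicts the length bound.

Cover $N$ by the components $O_i$ of the preimages of the open vertex stars of a fine triangulation of $T$. The nerve of this cover has dimension at most $n-1$. By the claim and compactness, $c(\Psi(O_{i_0}\cup\dots\cup O_{i_j}))\in\QQ$ whenever these sets have a common point. Triangulate $N$ so finely that the closed star of each vertex $y$ lies in some $O_{i(y)}$. On the face poset of $N$, consider the monotone maps
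\[
f_1(\sigma)=c(\Psi(\sigma))\ \subseteq\ f_2(\sigma)=c\Big(\Psi\big(\textstyle\bigcup_{y\text{ vertex of }\sigma}O_{i(y)}\big)\Big).
\]
They are homotopic in $\QQ$, and $f_2$ factors through the nerve. If the triangulation is fine enough, then for every $x\in\sigma$ the graph $f_1(\sigma)$ lies in the smallest simplex $\tau_x$ of $X$ containing $\Psi(x)$. In particular, $f_1$ takes values in $\QQ_0$. By~\eqref{eq:inj}, we get $(f_1)_*[N]=0$ in $H_n(\QQ_0)$.

For $H\in\QQ_0$, let $E_H\subseteq\partial\Delta$ be the union of $u(H)$ and the face spanned by the vertices of $\Delta$ in $u(H)$. It is an interval or a face with intervals attached, hence contractible, and it increases with $H$. By the carrier lemma, there is a map $g:\QQ_0\to\partial\Delta$ taking each $\mathcal C(H)$ into $E_H$. The points $g(f_1(x))$ and $u(\Psi(x))$ both lie in the convex set $u(\tau_x)\subseteq\partial\Delta$. Therefore $u_*[\Sigma]=g_*(f_1)_*[N]=0$, a contradiction.
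\end{proof}

\begin{proposition}\label{prop:sharp2}
The supremum of $\w/\rad$ over closed orientable Riemannian $n$-manifolds is $n+1$.
\end{proposition}

\begin{proof}
Let $X$ be obtained by joining a new point $p$ to each point $v$ of an $\eps$-net of $\Sigma$ by a leg of length $1$. Then $\rad(M)\leq1+2\eps$. Suppose that $\Psi=\pi\circ\varphi$ has length less than $(n+1)(1-2\eps)$ on the fibers of a sweepout.

In a fine triangulation of $N$, let $N_0$ be the union of the $n$-simplices whose image is not contained in the open ball $B(p,2\eps)$. Its boundary is a disjoint union of cycles $Z_v$, where $Z_v$ is mapped into the leg of $v$ inside this ball. Let $\psi:N_0\to\Sigma$ be $\Psi$ followed by the retraction $X\setminus\{p\}\to\Sigma$. It extends by constants to a map of nonzero degree on the cycle $\bar N$ obtained by coning off each $Z_v$.

A component of a fiber of $h_{|N_0}$ meets at most $n$ of the $Z_v$, and its image under $\psi$ has diameter less than $n+1$. Both properties persist under a close PL approximation of $h$. So we may assume that $h:N_0\to T$ is PL and onto, with connected fibers. The nerve $\mathcal N$ of the sets $T_v=h(Z_v)$ has dimension at most $n-1$. A partition of unity gives a map $g:\bigcup T_v\to\mathcal N$ taking $T_v$ into the open star of $v$. The space $T'=T\cup_g\mathcal N$ satisfies $H_n(T')=0$. By coning inside the stars, $h$ extends to $\bar h:\bar N\to T'$.

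Map $\mathcal N$ affinely to $\R^{n+1}$ by $v\mapsto v$. By the diameter bound, this extends to a map $\chi:T'\to\R^{n+1}$ which stays within $O(n)$ of $\Sigma$ and satisfies $|\chi\circ\bar h-\psi|=O(n)$. Since $\Sigma$ is large, $\psi$ factors through $T'$ up to homotopy. This contradicts the fact that its degree is nonzero.
\end{proof}

Propositions~\ref{prop:sharp1} and~\ref{prop:sharp2} complete the proof of Theorem~\ref{theo:B}.

\begin{example}\label{ex:nonor}
Let $Y$ be a closed flat nonorientable $n$-manifold. Join two copies of $Y$ by thin necks at the points of an $\eps$-net, gluing each neck by a reflection. The resulting manifold $M$ has a map $\pi:M\to Y$ which changes distances by $O(\eps)$ and has degree $2$ with coefficients in the orientation system. Since $\pi_*[M]=0$ modulo $2$, we have $\FR(M)=O(\eps)$, and so $\w(M)=O(\eps)$. A slicing with very short fibers would make $\pi$ factor through an $(n-1)$-polyhedron up to homotopy. Hence $\SW(M)$ stays bounded away from zero.
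\end{example}

\section{Surfaces and pants decompositions}

We show that Theorem~\ref{theo:A} fails for surfaces, and we prove Theorem~\ref{theo:D}.

\medskip

The \emph{faces} of a graph embedded in an oriented surface are the boundary curves of its regular neighborhood. We use two moves: \emph{deleting} an edge, and \emph{splitting} a face in two along a simple path joining two of its corners, which doubles the path. Each move cuts the neighborhood along an arc, and so removes from it a pair of pants bounded by old and new faces. Suppose that the complement of the graph consists of disks and annuli, and that we remove all edges by such moves. Then the faces which have appeared cut the surface into disks, annuli and pairs of pants. In genus at least $2$, they therefore contain a pants decomposition.

\begin{example}\label{ex:surf}
Apply deletions to the fibers over the vertices of a simplicial slicing with fibers of length at most $L$. This gives a pants decomposition with geodesic lengths at most $2L$. With probability tending to one, a Weil--Petersson random surface of genus $g$ has diameter $O(\log g)$, see~\cite{mir}, and all its pants decompositions have total length at least $g^{7/6-\eps}$, see~\cite{GPY}. For such surfaces, $\w=O(\log g)$ while $\SW\geq\frac16g^{1/6-\eps}$.
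\end{example}

As in~\cite{par}, we treat the edges in batches. To keep each face short, we use two standard tools from graph theory: decomposition into expanders, see~\cite{KVV}, and random sparsification.

\begin{proof}[Proof of Theorem~\ref{theo:D}]
The thick part of the surface has a triangulation with $O(g)$ edges of bounded length and with bounded degrees, and the thin part consists of annuli; see~\cite[\S4.5]{bus} or~\cite[\S2]{par}. Replacing vertices by small trees, we obtain a graph with $N=O(g)$ vertices of degree at most $3$, whose faces have bounded length and whose complement consists of disks and annuli. We count lengths in edges, write $|A|$ for the number of vertices of $A$, and assume that $N$ is large. Let
\[
\ell=\log N,\quad f=\frac{N^{1/8}}\ell,\quad L=\frac Nf,\quad\phi=\frac1{f\ell},\quad\lambda=\frac\ell\phi,\quad\rho=\frac{c\,L}{(f\ell)^4},
\]
where $c>0$ is a small constant. It suffices to remove all edges while keeping all faces of length $O(L)$.

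\medskip
\noindent\emph{Step 1: expansion.} As long as some component has a set $A$ of at most half of its vertices with fewer than $\phi|A|$ outgoing edges, delete these edges. A vertex belongs to $A$ at most $\log_2N$ times. So we delete $O(\phi N\ell)=O(L)$ edges, and all faces have length at most $C_0L$ for some constant $C_0\geq100$. We now treat each component $G$ separately. We may assume that $|G|\geq2L$. By expansion, the diameter of $G$ is $O(\lambda)$.

\medskip
\noindent\emph{Step 2: a reserve of paths.} Partition a shortest path tree of $G$ into subtrees, called \emph{clusters}, with at most $4\rho$ vertices, all but one having at least $\rho$ vertices. Each has diameter $O(\lambda)$. Select each edge of $G$ independently with probability $C_1\lambda/\rho$, and let $H$ be the union of the clusters and the selected edges.

Let $A\subseteq A'$ be unions of clusters with $L\leq|A|\leq|G|/2$ and $|A'|\leq(1+\phi/6)|A|$. At least $\phi|A|/2$ edges join $A$ to the complement of $A'$. The probability that none is selected is at most $N^{-C_1|A|/2\rho}$, and there are $N^{O(|A|/\rho)}$ such pairs with a given $|A|$. So, for $C_1$ large, we can fix a selection of $O(N\lambda/\rho)$ edges for which this never happens.

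Suppose that some clusters are declared \emph{spoiled}, and that
\begin{equation}\label{eq:spoil}
\text{the spoiled clusters have at most $\phi L/12$ vertices in total.}
\end{equation}
A union $A$ of unspoiled clusters with $L\leq|A|\leq|G|/2$ then grows by a factor at least $1+\phi/12$ when we add the unspoiled clusters adjacent to it in $H$. Hence any two sets of at least $L$ unspoiled vertices are joined by a simple path of $H$ which meets only $O(\lambda)$ clusters, all unspoiled.

\medskip
\noindent\emph{Step 3: deleting the edges outside $H$.} We proceed in rounds, each starting with faces of length at most $C_0L$. Distribute the faces into $O(f)$ groups of total length at most $2C_0L$. For some two groups, a proportion at least ${\rm const}/f^2$ of the remaining edges outside $H$ have both sides in their union. Delete these edges. The faces so created have total length at most $4C_0L$.

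If a face is now longer than $C_0L$, each of two opposite quarters of it passes through at least $L$ unspoiled vertices. Split the face along a path given by Step~2, and declare the clusters met by this path spoiled. The path has length $O(\lambda\rho)\leq L$, so each new face has at most $\frac45$ of the length of the old one. After a bounded number of splittings, all faces again have length at most $C_0L$.

After $O(f^2\ell)$ rounds, no edge outside $H$ remains. The spoiled clusters then have $O(f^2\ell\lambda\rho)=O(c\,\phi L)$ vertices, with an implied constant independent of $c$. Thus, \eqref{eq:spoil} holds throughout if $c$ is small.

\medskip
\noindent\emph{Step 4: the remaining edges.} Delete leaves repeatedly, which only shortens faces. What is left of an unspoiled cluster lies in the subtree spanned by the endpoints of the selected edges. The graph therefore has $O(N\lambda^2/\rho)+O(L)=O(L)$ edges, and we can delete them in any order. Since $L=N^{7/8}\log N$, the theorem follows.
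\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} F.~Balacheff, S.~Sabourau, \emph{Diastolic and isoperimetric inequalities on surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem{bjo} A.~Bj\"orner, \emph{Topological methods}, Handbook of combinatorics, Elsevier, 1995.

\bibitem{BCL} H.~Brezis, J.-M.~Coron, E.~Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986).

\bibitem{bus} P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{coh} M.~Cohen, \emph{Simplicial structures and transverse cellularity}, Ann. of Math. 85 (1967).

\bibitem{gro83} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).

\bibitem{guth10} L.~Guth, \emph{Metaphors in systolic geometry}, Proc. ICM 2010, Vol.~II.

\bibitem{guth17} L.~Guth, \emph{Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. 9 (2017).

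\bibitem{GPY} L.~Guth, H.~Parlier, R.~Young, \emph{Pants decompositions of random surfaces}, Geom. Funct. Anal. 21 (2011).

\bibitem{KVV} R.~Kannan, S.~Vempala, A.~Vetta, \emph{On clusterings: good, bad and spectral}, J. ACM 51 (2004).

\bibitem{LZ} Y.~Liokumovich, X.~Zhou, \emph{Sweeping out $3$-manifold of positive Ricci curvature by short $1$-cycles via estimates of min-max surfaces}, Int. Math. Res. Not. (2018).

\bibitem{mir} M.~Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem{nab} A.~Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. 26 (2022); arXiv:1909.12225.

\bibitem{NRS} A.~Nabutovsky, R.~Rotman, S.~Sabourau, \emph{Sweepouts of closed Riemannian manifolds}, Geom. Funct. Anal. 31 (2021); arXiv:2007.14954.

\bibitem{pap} P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30 (2020); arXiv:1909.03738.

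\bibitem{par} H.~Parlier, \emph{The full length of short pants}, arXiv:2611.12473.

\bibitem{rot} R.~Rotman, \emph{The length of a shortest geodesic net on a closed Riemannian manifold}, Topology 46 (2007).

\end{thebibliography}

\end{document}
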